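# One-dimensional reduction and optimal Liouville theorems for the $p$-Laplacian on $\mathsf{CD}(0,N)$ spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $-\Delta_pu=f(u)$, $1<p<\infty$, on metric measure spaces satisfying the curvature-dimension condition $\mathsf{CD}(0,N)$. The space need not be infinitesimally Hilbertian, and its geodesics may branch. We show that the maximal slope of a bounded solution, as a function of the level, is the slope of a monotone solution on a one-dimensional $\mathsf{CD}(0,N)$ space, on each interval of levels where it is positive.

The proof rests on a two-point maximum principle. We derive it from an entropy-transport problem with quadratic cost and transfer it to every $p$ by comparison with functions of unit slope.

As a consequence, the Liouville theorems of Gidas–Spruck and Serrin–Zou hold on every $\mathsf{CD}(0,N)$ space in the whole subcritical range, with universal local bounds. For bounded solutions the Pohozaev condition $sf(s)\le p^*\int_0^sf$ suffices, the critical power being the only exception.

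**Contents.** 1 Introduction · 2 The $p$-Laplace equation on $\mathsf{CD}(0,N)$ spaces · 3 A two-point principle via entropy-transport · 4 Change of the exponent and localization · 5 Reduction to weighted intervals · 6 Discussion of the one-dimensional problem · 7 Proof of the Liouville theorems

## 1 Introduction

In [GS81] Gidas and Spruck proved that $-\Delta u=u^q$ has no positive solution in $\mathbb R^N$ if $1<q<\frac{N+2}{N-2}$. Serrin and Zou [SZ02] extended this to
$$-\Delta_pu=u^q,\qquad p-1<q<p^*-1,\tag{1.1}$$
where $p^*=\frac{Np}{N-p}$ for $p<N$, and we put $p^*=\infty$ otherwise. He, Sun, and Wang [HSW24] reached the same range on complete manifolds with nonnegative Ricci curvature. Here we show that these theorems follow from the condition $\mathsf{CD}(0,N)$ of Lott–Villani [LV09] and Sturm [St06] alone.

To our knowledge this was open, and for $p\ne2$ it was open even on $\mathsf{RCD}(0,N)$ spaces. The classical proofs differentiate the equation and use Bochner's formula. The class $\mathsf{CD}(0,N)$, however, contains all $N$-dimensional normed spaces. In this class there is no Hessian, the $p$-Laplacian may be multivalued, and the equation cannot be linearized. Moreover, the curvature condition concerns the quadratic transport cost, whereas $\Delta_p$ is associated with the exponent $p'=p/(p-1)$.

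We treat the general equation
$$-\Delta_pu=f(u),\tag{1.2}$$
where $f$ is merely continuous and $F$ denotes a primitive of $f$. Solutions are continuous Sobolev functions satisfying (1.2) in the variational sense of Definition 2.1.

### 1.1 The maximal slope and the two-point principle

For a bounded nonconstant solution $u$ on the whole space, consider
$$G(a)=\lim_{\tau\downarrow0}\ \sup\big\{\operatorname{lip}u(x)\ \big|\ |u(x)-a|<\tau\big\}.\tag{1.3}$$
In the first part of the paper we prove that $G$ is finite and continuous, and that it vanishes at $\inf u$ and $\sup u$. Moreover, on each component of $\{G>0\}$ the function $z$ defined by $z'=G(z)$ solves
$$-\big(h\,(z')^{p-1}\big)'=h\,f(z)\qquad\text{for a weight $h$ such that $h^{1/(N-1)}$ is concave},\tag{1.4}$$
see Theorem 5.4 and Corollary 5.5. A closed interval with such a weight is itself a $\mathsf{CD}(0,N)$ space. Hence a Liouville theorem for bounded solutions holds on all $\mathsf{CD}(0,N)$ spaces if and only if it holds on these intervals.

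The main tool is a two-point principle, which reads formally as follows. Suppose that $r_0(x)+r_1(y)+d(x,y)$ has a minimum at two points at distance $\ell>0$, and that $\Delta_pr_i\le k_i$ there. Then
$$k_0+k_1\ge0\qquad\text{and}\qquad k_0+k_1+\frac{\ell\,k_0k_1}{N-1}\ge0.\tag{1.5}$$

Section 3 proves this for $p=2$. An unbalanced transport problem selects two measures near the contact set. The optimality conditions tie their densities to the Kantorovich potentials, so the entropy can be estimated along any geodesic joining them.

Section 4 removes the restriction on $p$. For functions of unit slope all $p$-Laplacians agree. A backward and a forward distance transform therefore allow us to replace $r_0$ and $r_1$ by supersolutions for the exponent $2$. The same step handles minima that are only almost attained.

### 1.2 Liouville theorems

In the second part we take $f>0$ on $(0,\infty)$ and $F(0)=0$. For $p<N$ we consider the Pohozaev condition
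$$s\,f(s)\le p^*F(s).\tag{1.6}$$
Theorem 7.1 shows that, under (1.6), a bounded solution $u\ge0$ on a $\mathsf{CD}(0,N)$ space vanishes unless $f(s)=cs^{p^*-1}$ on $[0,\sup u]$.

Boundedness can be dropped if
$$\beta F(s)\le s\,f(s)\le\alpha F(s)\qquad\text{with }p<\beta\le\alpha<p^*.\tag{1.7}$$
In this case Theorem 7.2 gives
$$F(u(x))\le C(N,p,\alpha,\beta)\,R^{-p}\,u(x)^p$$
for every nonnegative solution in a neighborhood of $\overline B_R(x)$. This covers (1.1). No differentiability of $f$ and no monotonicity of $f(s)/s^{p^*-1}$ is required.

### 1.3 Related work and outlook

The closest nonsmooth results known to us concern $p=2$ on $\mathsf{RCD}$ spaces, where the Laplacian is linear. These are Lu's gradient estimates and universal bounds [Lu26] and the work [Pre1] on the parabolic equation.

In $\mathbb R^N$, Li and Zhang [LZ03] treat $p=2$ when $f(s)/s^{2^*-1}$ is nonincreasing. Quittner and Souplet [QS24] use a strict Pohozaev-type condition, with additional growth restrictions. On smooth manifolds, sharp gradient comparison and universal estimates for $p$-Laplace equations are studied in [Pre2, Pre3]. We claim no priority for the smooth case.

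Several ideas that we use are due to others.

- Comparison of gradients with one-dimensional models goes back to Modica [Mo85], Kröger [Kr92], and Bakry–Qian [BQ00]. Its two-point form on manifolds, including the barriers of Section 5, is that of Andrews and Xiong [AX19].
- Mondino and Semola [MS21] propagate Laplacian bounds by the Hopf–Lax formula on $\mathsf{RCD}$ spaces.
- Contact sets of forward and backward transforms are used in [Vi09, Ch. 7] and [LMS23, Sec. 4]. Problem (3.2) is a dual entropy-transport problem in the sense of [LMS18].
- The comparison between derivatives along geodesics and variations of the energy comes from [AGS14, Gi15].
- The Pohozaev function of Section 6 is known for model manifolds [BFG14], and the blow-up in Section 7 follows [PQS07].

We do not classify the solutions for the critical power, and we do not treat unbounded solutions under (1.6) alone.

**Main notation**

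| Symbol | Meaning |
|---|---|
| $S(\mu)$ | Rényi functional, Section 2.1 |
| $\operatorname{lip}v,\ \operatorname{lip}^-v,\ \lvert Dv\rvert$ | slope, descending slope, minimal weak upper gradient |
| $\mathrm{Lip}_c(U)$ | Lipschitz functions with compact support in $U$ |
| $\mathcal P(k,\Lambda)$ | class of supersolutions, Definition 2.2 |
| $\Sigma$ | set of limiting triples of two levels and a distance, Section 5.1 |
| $Y,W,\Phi,\kappa$ | a barrier and its associated functions, (5.1) |
| $G,\ E$ | maximal slope and its energy, (5.3) |

## 2 The $p$-Laplace equation on $\mathsf{CD}(0,N)$ spaces

In this section we collect the published results that we need. Throughout, $p,N\in(1,\infty)$. The space $(X,d)$ is complete and separable, and $\mathfrak m$ is a Borel measure with full support that is finite on bounded sets. Integrals are taken with respect to $\mathfrak m$ unless indicated otherwise.

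### 2.1 The curvature-dimension condition

For $\mu=\rho\,\mathfrak m+\mu^\perp$ let $S(\mu)=\int\rho^{1-1/N}$. We assume that $X$ satisfies $\mathsf{CD}(0,N)$ in the sense of [St06]. Then $X$ is proper and geodesic, and $R\mapsto\mathfrak m(B_R(x))/R^N$ is nonincreasing.

Moreover, let $\mu_0,\mu_1\ll\mathfrak m$ have bounded supports and equal finite mass. Then there is a measure $\pi$ on constant-speed geodesics $\gamma:[0,1]\to X$ with two properties. The law of $(\gamma_0,\gamma_1)$ is an optimal coupling of $\mu_0$ and $\mu_1$ for the cost $d^2$, and the laws $\mu_t$ of $\gamma_t$ satisfy
$$S(\mu_t)\ge(1-t)S(\mu_0)+tS(\mu_1).\tag{2.1}$$
See [Vi09, Ch. 7] for the representation by $\pi$.

### 2.2 Sobolev calculus

We write
$$\operatorname{lip}v(x)=\limsup_{y\to x}\frac{|v(y)-v(x)|}{d(x,y)},\qquad \operatorname{lip}^-v(x)=\limsup_{y\to x}\frac{(v(x)-v(y))_+}{d(x,y)}.$$
We use the Newtonian space $W^{1,p}$ and the minimal $p$-weak upper gradient $|Dv|$. By [Ra12], $X$ supports a weak $(1,1)$-Poincaré inequality with constants depending only on $N$. The following facts are therefore available, see [BB11] for a general reference.

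**(S1)** $|Dv|=|D\tilde v|$ a.e. on $\{v=\tilde v\}$. For locally bounded Sobolev functions and $\chi,\Theta\in C^1$ we have $|D\chi(v)|=|\chi'(v)||Dv|$ and $|D\Theta(v_1,v_2)|\le\sum_i|\partial_i\Theta|\,|Dv_i|$.

**(S2)** If $v$ is locally Lipschitz, then $|Dv|=\operatorname{lip}v$ a.e., for every $p$ [Ch99]. Also $\operatorname{lip}^-v$ is an upper gradient of $v$ [AGS14]. Hence $|Dv|\le\operatorname{lip}^-v$ a.e., and $v$ is $L$-Lipschitz if $\operatorname{lip}^-v\le L$ on all of $X$.

**(S3)** A bounded $v\in W^{1,p}$ with compact support in an open set $U$ is the $W^{1,p}$-limit of uniformly bounded Lipschitz functions supported in a fixed compact subset of $U$. They can be chosen nonnegative if $v\ge0$.

**(S4)** There are $\sigma>1$ and $C$, depending only on $N$, with the following property [HK00, Thm. 5.1]. If $B$ is a ball of radius $R$, $\mathfrak m(B)=1$, and $v_B$ is the mean of $v$ over $B$, then $\|v-v_B\|_{L^\sigma(B)}\le CR\int_X|Dv|$.

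### 2.3 Solutions

**Definition 2.1 (Solutions).** Let $\Omega\subset X$ be open. A function $u\in C(\Omega)\cap W^{1,p}_{\rm loc}(\Omega)$ solves (1.2) in $\Omega$ if
$$\frac1p\int\big(|D(u+v)|^p-|Du|^p\big)\ge\int f(u)\,v\qquad\text{for all }v\in\mathrm{Lip}_c(\Omega).\tag{2.2}$$

This says that $f(u)$ lies in the subdifferential of the $p$-energy at $u$. It is the usual weak formulation whenever the energy is differentiable, for instance on manifolds and on $\mathsf{RCD}$ spaces. By (S3), inequality (2.2) extends to bounded $v\in W^{1,p}$ with compact support in $\Omega$.

**Definition 2.2 (The class $\mathcal P(k,\Lambda)$).** A function $r\in C(U)\cap W^{1,p}_{\rm loc}(U)$ belongs to $\mathcal P(k,\Lambda)$ in the open set $U$ if, with $g=|Dr|$,
$$\int_{\{w>0\}}\Big(g^{p-1}\big(|D\zeta|-g\big)+\big(k+\Lambda|g^p-1|\big)w\Big)\ge0\tag{2.3}$$
whenever $\zeta$ is Lipschitz and $w=(\zeta-r)_+$ has compact support in $U$.

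This is a weak form of $\Delta_pr\le k+\Lambda\big||Dr|^p-1\big|$.

**Lemma 2.3 (Functions of a solution).** *Let $u$ solve (1.2) in $U$. Let $\chi$ be of class $C^2$ with $\chi'\ne0$ on an interval containing $u(U)$, and assume that on this interval*
$$(p-1)\frac{|\chi''|}{\chi'^2}\le\Lambda,\qquad(p-1)\frac{\chi''}{\chi'^2}-f\,|\chi'|^{p-2}\chi'\le k.\tag{2.4}$$
*Then $\chi(u)\in\mathcal P(k,\Lambda)$ in $U$.*

*Proof.* Replacing $u$ by $-u$ if necessary, we assume $\chi'>0$. Let $w=(\zeta-\chi(u))_+$ and $v=\chi'(u)^{p-1}w$. For small $t>0$, (S1) gives on $\{w>0\}$
$$|D(u+tv)|\le|Du|+t\Big(\big((p-1)\chi'^{\,p-2}\chi''w-\chi'^{\,p}\big)|Du|+\chi'^{\,p-1}|D\zeta|\Big).$$
We insert $tv$ in (2.2), divide by $t$, and let $t\downarrow0$. With $g=\chi'|Du|$ we obtain
$$\int_{\{w>0\}}\Big(g^{p-1}(|D\zeta|-g)+\Big((p-1)\frac{\chi''}{\chi'^2}\,g^p-f\chi'^{\,p-1}\Big)w\Big)\ge0 .$$
Now (2.4) gives (2.3). ∎

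## 3 A two-point principle via entropy-transport

This section contains our only direct use of (2.1). All functions in it are Lipschitz, and $p$ plays no role.

**Definition 3.1 (Superminimizers).** A $2$-Lipschitz function $\varphi:X\to\mathbb R$ is a *$k$-superminimizer* in an open set $O$ if the following holds. Whenever $0\le v\in\mathrm{Lip}_c(O)$ and $\varphi+tv$ is $2$-Lipschitz for all small $t>0$, we have
$$\frac12\int\big(|D(\varphi+tv)|^2-|D\varphi|^2\big)+kt\int v\ge0\qquad\text{for all small }t>0.$$

**Theorem 3.2 (Two-point principle for the exponent 2).** *For $i=0,1$ let $\varphi_i$ be a $k_i$-superminimizer in an open set $O_i\subset A_i$, where $A_0$ and $A_1$ are disjoint compact sets. Assume that all minimizers of*
$$\varphi_0(x)+\varphi_1(y)+d(x,y)\qquad\text{over }A_0\times A_1$$
*lie in $O_0\times O_1$. Then (1.5) holds for the distance $\ell$ of each minimizing pair.*

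*Proof.* *Step 1: Passage to the quadratic cost.* Fix a minimizing pair. Adding constants, we assume that $\varphi_0$ and $\varphi_1$ vanish at it. Then $d(x,y)\ge\ell-\varphi_0(x)-\varphi_1(y)$ on $A_0\times A_1$. We intersect $A_i$ with $\{|\varphi_i|\le\ell/2\}$ and $O_i$ with $\{|\varphi_i|<\ell/2\}$, so that the right-hand side is nonnegative.

Fix $\lambda_0>0$, put $\lambda_1=1/\lambda_0$, and define
$$\Psi_i(s)=\ell s+\tfrac12(\lambda_i-1)s^2+s^4 .$$
Then
$$\Psi_0(s_0)+\Psi_1(s_1)+\tfrac12(\ell-s_0-s_1)^2-\tfrac12\ell^2=\tfrac1{2\lambda_0}(\lambda_0s_0+s_1)^2+s_0^4+s_1^4.$$
Consequently
$$\mathcal D(x,y):=\Psi_0(\varphi_0(x))+\Psi_1(\varphi_1(y))+\tfrac12\big(d(x,y)^2-\ell^2\big)$$
is nonnegative on $A_0\times A_1$. It vanishes exactly where $\varphi_0(x)=\varphi_1(y)=0$ and $d(x,y)=\ell$, and this is a nonempty compact subset of $O_0\times O_1$.

By compactness, $\{\mathcal D\le\theta\}\subset O_0\times O_1$ for small $\theta>0$. Uniformly on this set,
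$$d\to\ell,\qquad\Psi_i'(\varphi_i)\to\ell,\qquad\Psi_i''(\varphi_i)\to\lambda_i-1\qquad\text{as }\theta\downarrow0.\tag{3.1}$$

*Step 2: Choice of the measures.* Let $\nu=2N/(N-1)$. Among continuous functions $\xi_i$ on $A_i$ we solve
$$\text{minimize }\ \sum_{i=0}^1\int_{A_i}\big(\xi_i-\Psi_i(\varphi_i)\big)_+^{\nu+1}\quad\text{subject to}\quad\xi_0(x)+\xi_1(y)+\tfrac12d(x,y)^2\ge\tfrac12\ell^2+\theta.\tag{3.2}$$
Replacing first $\xi_0$ and then $\xi_1$ by the smallest admissible function makes a minimizing sequence equi-Lipschitz. The functional then bounds the sequence from above, and the constraint bounds it from below. So a Lipschitz minimizer exists.

Put $w_i=(\xi_i-\Psi_i(\varphi_i))_+$ and $\mu_i=w_i^\nu\,\mathfrak m|_{A_i}$. The constraint is convex, so
$$\sum_i\int(\tilde\xi_i-\xi_i)\,d\mu_i\ge0\qquad\text{for all admissible }(\tilde\xi_0,\tilde\xi_1).$$
Testing with $(\xi_0\pm1,\xi_1\mp1)$ shows that $\mu_0$ and $\mu_1$ have equal mass. This mass is positive, because $w_0(x)+w_1(y)\ge\theta$ on $\{\mathcal D=0\}$.

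The same inequality says that, up to an additive constant, $(-\xi_0,-\xi_1)$ solves the dual Kantorovich problem for $\mu_0,\mu_1$ and the cost $d^2/2$. Let $\pi$ be as in (2.1), and let $\Gamma$ be the support of the law of $(\gamma_0,\gamma_1)$. By Kantorovich duality [Vi09, Thm. 5.10], the constraint in (3.2) is an equality on $\Gamma$. Therefore
$$w_0(x)+w_1(y)+\mathcal D(x,y)=\theta\qquad\text{on }\Gamma.$$

In particular $\Gamma\subset\{\mathcal D\le\theta\}$, and $\operatorname{supp}\mu_i$ is a compact subset of $O_i$. We redefine $w_i=0$ outside $O_i$, which does not change $\mu_i$. Then $w_i\in\mathrm{Lip}_c(O_i)$ and $w_i\le\theta$.

Every $x$ with $w_0(x)>0$ belongs to some pair $(x,y)\in\Gamma$. For each such pair,
$$\xi_0(x')-\xi_0(x)\ge\tfrac12\big(d(x,y)^2-d(x',y)^2\big)\quad\text{for }x'\in A_0,\qquad\text{hence}\quad\operatorname{lip}^-\xi_0(x)\le d(x,y).\tag{3.3}$$

*Step 3: The derivative of $S$.* In this step and the next we drop the index $0$ from $w,\xi,\varphi,\Psi$. We write $g=\operatorname{lip}\varphi$, $\hat g=\Psi'(\varphi)g$, and $d=d(\gamma_0,\gamma_1)$. In integrals with respect to $\pi$, functions on $X$ are evaluated at $\gamma_0$ unless indicated otherwise.

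Let $w^t=\max\{w,t\}$. Young's inequality gives
$$\rho^{1-1/N}\le\big(1-\tfrac1N\big)\rho\,(w^t)^{2-\nu}+\tfrac1N(w^t)^2\qquad\text{for all }\rho\ge0.$$
All $\mu_t$ are supported in one ball, and $S(\mu_0)=\int w^2=\int w^{2-\nu}d\pi$. Thus
$$S(\mu_t)-S(\mu_0)\le\big(1-\tfrac1N\big)\int\Big(w^t(\gamma_t)^{2-\nu}-w^t(\gamma_0)^{2-\nu}\Big)d\pi+O(t^2).$$

The numbers $w^t(\gamma_t)$ and $w^t(\gamma_0)$ are at least $t$ and differ by at most $Ct$, so they are comparable. Hence the integrand divided by $t$ is bounded by $Cw(\gamma_0)^{1-\nu}$, which is $\pi$-integrable. By (3.3), for $\pi$-a.e. $\gamma$,
$$\liminf_{t\downarrow0}\frac{w(\gamma_t)-w(\gamma_0)}t\ge d^2-d\hat g\ge\hat g\big(|D\xi|-\hat g\big)+(d-\hat g)^2 .$$
Since $(1-\frac1N)(\nu-2)=\frac2N$, Fatou's lemma and (2.1) yield
$$N\big(S(\mu_1)-S(\mu_0)\big)\le-2\int w\,\hat g\big(|D\xi|-\hat g\big)-2\int w^{1-\nu}(d-\hat g)^2d\pi.\tag{3.4}$$

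*Step 4: Use of the superminimizing property.* Let $v=\Psi'(\varphi)w^2$. For small $\theta$ this is a nonnegative element of $\mathrm{Lip}_c(O_0)$. On $O_0$ it is a $C^1$ function of $(\varphi,\xi)$, with partial derivatives
$$v_\varphi=\Psi''w^2-2\Psi'^2w,\qquad v_\xi=2\Psi'w\ge0.$$

For small $t$ we have $1+tv_\varphi>0$. At a point $x$ with $w(x)>0$, (3.3) therefore gives
$$\operatorname{lip}^-(\varphi+tv)\le2+2tw\big(\Psi''w-2\Psi'^2+\Psi'\,d(x,y)\big).$$
For small $\theta$ the bracket is negative, by (3.1) and $w\le\theta$. Where $w=0$ we have $\operatorname{lip}v=0$. By (S2), $\varphi+tv$ is $2$-Lipschitz.

We may thus apply Definition 3.1. Using $|D(\varphi+tv)|\le g+t(v_\varphi g+v_\xi|D\xi|)$ and letting $t\downarrow0$, we find
$$-2\int w\,\hat g\big(|D\xi|-\hat g\big)\le\int w^2\big(\Psi''g^2+k_0\Psi'\big).$$
Together with (3.4) and $w\le\theta$, this gives
$$N\big(S(\mu_1)-S(\mu_0)\big)\le\int w^{2-\nu}\Big(\Psi''g^2+k_0\Psi'-\frac2\theta\,(d-\Psi'g)^2\Big)d\pi .$$

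Recall that $0\le g\le2$. By (3.1), the last term in the bracket tends to $-\infty$ as $\theta\downarrow0$, uniformly for $g$ away from $1$. Hence the bracket is at most $\lambda_0-1+\ell k_0+o(1)$.

*Step 5: Conclusion.* Put $b_i=1+\ell k_i/(N-1)$. We have shown that
$$N\,S(\mu_1)\le\big((N-1)b_0+\lambda_0+o(1)\big)S(\mu_0),$$
and the same holds with the indices exchanged. Multiplying the two inequalities and letting $\theta\downarrow0$, we obtain
$$\big((N-1)b_0+\lambda_0\big)\big((N-1)b_1+1/\lambda_0\big)\ge N^2,$$
with both factors nonnegative.

Since $\lambda_0>0$ is arbitrary, $b_0,b_1\ge0$. Taking the infimum over $\lambda_0$ gives $(N-1)\sqrt{b_0b_1}+1\ge N$. Thus $b_0b_1\ge1$, and so $b_0+b_1\ge2$. These are the two inequalities in (1.5). ∎

## 4 Change of the exponent and localization

We now extend Theorem 3.2 to the classes $\mathcal P(k,\Lambda)$. The link is a notion of subharmonicity that involves no exponent.

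**Definition 4.1 (Subharmonic functions of unit slope).** Let $\eta:X\to\mathbb R$ be $1$-Lipschitz with $\operatorname{lip}\eta=1$ in a bounded open set $V$. We call $\eta$ *$k$-subharmonic* in $V$ if
$$\int_V\big(|D(\eta-v)|-1\big)\ge k\int_Vv\qquad\text{for all }0\le v\in\mathrm{Lip}_c(V).\tag{4.1}$$

By (S3), inequality (4.1) then holds for all bounded nonnegative $v\in W^{1,p}$ with compact support in $V$.

**Lemma 4.2 (Replacement by a superminimizer).** *Let $\eta$ and $V$ be as above, and suppose that $\eta$ is not $k$-subharmonic in $V$. Then there are a compact set $A\subset V$ and a $2$-Lipschitz function $\varphi\le\eta$ such that $O=\{\varphi<\eta\}$ is a nonempty subset of $A$ and $\varphi$ is a $k$-superminimizer in $O$.*

*Proof.* Let $v$ violate (4.1), and put
$$\mathcal J(\varphi)=\int_V\big(\tfrac12|D\varphi|^2+k\varphi\big).$$
On $V$ we have
$$\tfrac12\big(|D(\eta-tv)|^2-1\big)=|D(\eta-tv)|-1+O(t^2)\le t\big(|D(\eta-v)|-1\big)+O(t^2).$$
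So we can fix $t>0$ such that $tv$ is $1$-Lipschitz and $\mathcal J(\eta-tv)<\mathcal J(\eta)$.

Minimize $\mathcal J$ among $2$-Lipschitz functions with $\eta-tv\le\varphi\le\eta$. A minimizer exists by the Arzelà–Ascoli theorem and the lower semicontinuity of the energy, and it differs from $\eta$. The variations in Definition 3.1 are admissible for this problem when their parameter is small. The claim follows with $A=\operatorname{supp}v$. ∎

**Theorem 4.3 (Two-point principle for all exponents).** *Given $p,N,\Lambda$, and $\varepsilon>0$, there is $c_0\in(0,1]$, and for each $c\in(0,c_0]$ there is $R_0\ge1$, such that the following holds for all $R\ge R_0$ in every $\mathsf{CD}(0,N)$ space.*

*Let $K_0,K_1$ be disjoint compact sets, let $U_i\subset K_i$ be open in $X$, and let $r_i\in C(K_i)$. Put $Z(x,y)=r_0(x)+r_1(y)+d(x,y)$ and assume:*

*(a) $r_i\in\mathcal P(k_i,\Lambda)$ in $U_i$ for $i=0,1$;*

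*(b) $Z\ge0$ on $K_0\times K_1$, and $Z(x_0,y_0)\le c/4$ for some pair $(x_0,y_0)$;*

*(c) every pair with $Z(x,y)\le2c$ and $d(x,x_0)\le R$ lies in $U_0\times U_1$.*

*Then there is a pair with $Z(x,y)\le2c$ such that (1.5) holds for $\ell=d(x,y)$, with $k_i+\varepsilon$ in place of $k_i$.*

*Proof.* The function $e(g)=(g^{p-1}-1)(g-1)$, $g\ge0$, is positive for $g\ne1$ and grows like $g^p$. Choose $C_0,C_1\ge1$ such that
$$\Lambda|g^p-1|\le\tfrac\varepsilon2+C_0\,e(g),\qquad1+g+g^{p-1}\le C_1\big(1+e(g)\big).$$
We set $c_0=1/(4C_0)$ and $\delta=c/R$, and we require $R\ge4C_1$.

*Step 1: The backward transform.* Define
$$\eta(x)=\max_{y\in K_1}\big(-r_1(y)-d(x,y)\big),\qquad V=\big\{x\in K_0\ \big|\ r_0(x)-\eta(x)<c,\ d(x,x_0)<R\big\}.$$
The function $\eta$ is $1$-Lipschitz. It has slope $1$ outside $K_1$, since it grows at unit rate along a geodesic towards a maximizer. On $K_0$ we have $r_0-\eta=\min_yZ(\cdot,y)\ge0$. By (c), $V$ is an open subset of $U_0$.

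We claim that, for large $R$, $\eta$ is not $(k_0+\varepsilon)$-subharmonic in $V$. Suppose that it is. For $0<s<c$ let
$$w_s=\big(\eta-\delta\,d(\cdot,x_0)+s-r_0\big)_+\quad\text{on }U_0,\qquad T(s)=\int w_s .$$
Then $w_s\le c$, and $w_s$ has compact support in $V$. The function $T$ is convex with $T'(s)=\mathfrak m(\{w_s>0\})$ a.e. By (b), $T(s)>0$ for $s>c/4$.

Let $g=|Dr_0|$. On $\{w_s>0\}$ we have $|D(\eta-w_s)|\le g+\delta$. Adding (4.1) and (2.3) gives
$$\int_{\{w_s>0\}}e(g)+\varepsilon T(s)\le\delta\int_{\{w_s>0\}}(1+g^{p-1})+\Lambda\int|g^p-1|\,w_s .$$
Since $C_1\delta\le\frac14$ and $C_0c\le\frac14$, we obtain
$$\frac12\int_{\{w_s>0\}}e(g)+\frac\varepsilon2\,T(s)\le C_1\delta\,T'(s).\tag{4.2}$$

*Step 2: Exponential against polynomial decay.* Multiplying $\mathfrak m$ by a constant, we assume $\mathfrak m(B_R(x_0))=1$. Then $T\le1$. Integrating (4.2) from $c/2$ to $c$ gives
$$T(c/2)\le e^{-\varepsilon R/(4C_1)}.\tag{4.3}$$

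Inequality (4.2) also gives
$$\int|Dw_s|\le\int_{\{w_s>0\}}(1+\delta+g)\le3C_1T'(s).$$
If $T'(s)\le\frac12$, then $\|w_s\|_{L^\sigma}$ is at most a constant times the left-hand side of (S4). Hölder's inequality then yields
$$T(s)\le CR\,T'(s)^{2-1/\sigma}.$$
After enlarging $C=C(p,N)$, this holds trivially if $T'(s)>\frac12$.

Put $\vartheta=(2-1/\sigma)^{-1}<1$. Integrating $T'\ge(T/CR)^\vartheta$ from $c/4$ to $c/2$, we get
$$T(c/2)^{1-\vartheta}\ge\tfrac c4(1-\vartheta)(CR)^{-\vartheta}.$$
This contradicts (4.3) when $R\ge R_0(p,N,\varepsilon,c)$, and the claim is proved.

*Step 3: The forward transform.* Lemma 4.2 provides a $(k_0+\varepsilon)$-superminimizer $\varphi_0$ in $O_0=\{\varphi_0<\eta\}\subset A_0\subset V$. Let $\theta_0=\max(\eta-\varphi_0)>0$ and $c'=\min\{c,\theta_0\}$. Define
$$\bar\eta(y)=\max_{x\in A_0}\big(-\varphi_0(x)-\theta_0-d(x,y)\big),\qquad V_1=\big\{y\in K_1\ \big|\ r_1(y)-\bar\eta(y)<c'\big\}.$$
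The function $\bar\eta$ is $1$-Lipschitz with slope $1$ on $K_1$. From $\varphi_0+\theta_0\ge\eta$ we get $\bar\eta\le r_1$ on $K_1$. Equality holds somewhere: take $x$ with $\varphi_0(x)+\theta_0=\eta(x)$, and then a maximizer $y$ in the definition of $\eta(x)$.

Let $y\in V_1$, and let $x$ be any maximizer in the definition of $\bar\eta(y)$. Then
$$\varphi_0(x)+\theta_0-\eta(x)\le\varphi_0(x)+\theta_0+r_1(y)+d(x,y)<c'.$$
It follows that
$$x\in O_0\qquad\text{and}\qquad Z(x,y)<r_0(x)-\eta(x)+c'<2c.\tag{4.4}$$
By (c), $V_1$ is an open subset of $U_1$.

The function $w=(\bar\eta+c'/2-r_1)_+$ is nonzero and has compact support in $V_1$. If $\bar\eta$ were $(k_1+\varepsilon)$-subharmonic in $V_1$, the derivation of (4.2) with $\delta=0$ would give $\int w\le0$. So it is not, and Lemma 4.2 provides a $(k_1+\varepsilon)$-superminimizer $\varphi_1$ in $O_1=\{\varphi_1<\bar\eta\}\subset A_1\subset V_1$.

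*Step 4: The new contact set.* Let $\theta_1=\max(\bar\eta-\varphi_1)>0$. On $A_0\times A_1$ we have
$$\varphi_1(y)+\theta_1\ge\bar\eta(y)\ge-\varphi_0(x)-\theta_0-d(x,y),$$
and both inequalities are equalities for some pair. The pairs with this property are therefore the minimizers of $\varphi_0(x)+\varphi_1(y)+d(x,y)$. Each of them satisfies $y\in O_1$ and (4.4). Theorem 3.2 now gives the result. ∎

## 5 Reduction to weighted intervals

To include the blow-up argument of Section 7, we work with a sequence. Let $X_n$ be $\mathsf{CD}(0,N)$ spaces and $\Omega_n\subset X_n$ open sets. Let $u_n:\Omega_n\to[a_*,a^*]$ solve $-\Delta_pu_n=f_n(u_n)$.

We assume that each $f_n$ is continuous, that $|f_n|\le\Lambda_0$, and that primitives $F_n$ converge uniformly on $[a_*,a^*]$ to a function $F$. Then $F$ is Lipschitz, and we write $f=F'$. A single bounded solution on $X$ corresponds to a constant sequence.

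### 5.1 Distances between levels and barriers

Let $\Sigma\subset[a_*,a^*]^2\times[0,\infty)$ be the set of all subsequential limits of
$$\big(u_n(x_n),\,u_n(y_n),\,d(x_n,y_n)\big)\qquad\text{with }\operatorname{dist}(x_n,X_n\setminus\Omega_n)\to\infty,$$
where $\operatorname{dist}(x,\emptyset)=\infty$. This set is closed and symmetric in its first two entries.

Triples can be *split*. If $(a,b,\ell)\in\Sigma$ and $a<a'<b$, then there are $(a,a',\ell_1)$ and $(a',b,\ell_2)$ in $\Sigma$ with $\ell_1+\ell_2=\ell$. This follows from the intermediate value theorem along geodesics.

A *barrier* on a compact interval $J\subset[a_*,a^*]$ is a function $Y\in C^1(J)$ with $Y>F$. We associate with it
$$W=\big(p'(Y-F)\big)^{1/p},\qquad\Phi(a)=\int^a\frac{ds}{W(s)},\qquad\kappa=-\frac{Y'}{W^{p-1}}.\tag{5.1}$$
For a solution with $|Du|=W(u)$, the number $\kappa(a)$ would be the mean curvature of $\{u=a\}$.

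Conversely, given a continuous $\kappa$, we can construct barriers by solving
$$Y'=-\kappa\,\big(p'(Y-F)\big)^{1/p'}.\tag{5.2}$$
On $\{Y>F\}$ the right-hand side is continuous and locally Lipschitz in $Y$.

**Lemma 5.1 (Comparison of two levels).** *Let $Y$ be a barrier on $J$. Suppose that $(a,b,\ell)$ maximizes $\Phi(b')-\Phi(a')-\ell'$ among all $(a',b',\ell')\in\Sigma$ with $a',b'\in J$. Suppose also that $a<b$ are interior points of $J$ relative to $[a_*,a^*]$. Then*
$$\kappa(b)\le\kappa(a)\qquad\text{and}\qquad\kappa(b)-\kappa(a)+\frac{\ell\,\kappa(a)\kappa(b)}{N-1}\le0 .$$

*Proof.* We pass to a subsequence along which pairs $(x_n,y_n)$ realize $(a,b,\ell)$. For large $n$ define $\Phi_n$ and $\kappa_n$ by (5.1) with $F_n$ in place of $F$. Then $\Phi_n'\to\Phi'$ and $\kappa_n\to\kappa$ uniformly, the functions $\Phi_n''$ are continuous and uniformly bounded, and
$$(p-1)\frac{\Phi_n''}{\Phi_n'^2}-f_n\Phi_n'^{\,p-1}=\kappa_n.$$

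Fix $\varepsilon>0$. For a constant $c>0$ chosen below, set
$$\chi_0(s)=\Phi_n(s)-\Phi_n(a)+(s-a)^4,\qquad\chi_1(s)=\Phi_n(b)-\Phi_n(s)+(s-b)^4-\ell+\tfrac c8.$$
Let $\tau<(b-a)/2$ be small and $n$ large. Then $\chi_0$ satisfies (2.4) for $|s-a|\le\tau$ with $k_0=\kappa(a)+\varepsilon$. Likewise $\chi_1$ satisfies (2.4) for $|s-b|\le\tau$ with $k_1=-\kappa(b)+\varepsilon$. The constant $\Lambda$ does not depend on $n$ or $c$.

With the constants of Theorem 4.3, choose $c\le c_0$ with $2c<\tau^4$, and then $R\ge\max\{R_0,\ell+1\}$. We put $r_i=\chi_i(u_n)$ and
$$K_0=\overline B_{2R}(x_n)\cap\{|u_n-a|\le\tau\},\qquad K_1=\overline B_{2R}(x_n)\cap\{|u_n-b|\le\tau\}.$$
The sets $U_i$ are defined in the same way, with the open ball and strict inequalities. Assumption (a) of Theorem 4.3 holds by Lemma 2.3.

As $n\to\infty$, all limits of triples coming from $K_0\times K_1$ belong to $\Sigma$. So the maximality of $(a,b,\ell)$ implies, for large $n$,
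$$Z(x,y)\ge(u_n(x)-a)^4+(u_n(y)-b)^4\qquad\text{on }K_0\times K_1.$$
Also $Z(x_n,y_n)\to c/8$, which gives (b) with $(x_0,y_0)=(x_n,y_n)$.

If $Z(x,y)\le2c$, then $|u_n(x)-a|<\tau$, $|u_n(y)-b|<\tau$, and $|d(x,y)-\ell|\le C\tau$. For small $\tau$ this gives (c).

Theorem 4.3 yields (1.5) for the constants $\kappa(a)+2\varepsilon$ and $-\kappa(b)+2\varepsilon$ and a distance within $C\tau$ of $\ell$. We let $\tau\downarrow0$ and then $\varepsilon\downarrow0$. ∎

### 5.2 The maximal slope

With the convention $\sup\emptyset=0$, we define
$$G(a)=\lim_{\tau\downarrow0}\ \sup\Big\{\frac{b'-a'}{\ell'}\ \Big|\ (a',b',\ell')\in\Sigma,\ a-\tau<a'<b'<a+\tau\Big\},\qquad E=\frac{G^p}{p'}+F.\tag{5.3}$$
Both functions are upper semicontinuous.

**Lemma 5.2 (Properties of $G$).**

1. *$G$ is bounded, and $G(a_*)=G(a^*)=0$.*
2. *If $(a,b,\ell)\in\Sigma$, $a<b$, and $W\ge G$ is positive and continuous on $[a,b]$, then $\ell\ge\int_a^bds/W(s)$. In particular, $G$ does not vanish identically on $[a,b]$.*
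3. *Let $a_0\in(a_*,a^*)$. Let $Y$ be a barrier near $a_0$ with $Y(a_0)=E(a_0)$ and $Y>E$ elsewhere. If all difference quotients of $\kappa$ near $a_0$ are at least $q$, then*
$$G(a_0)\,q+\frac{\kappa(a_0)^2}{N-1}\le0 .$$

*Proof.* *Assertion (1).* Fix $\varepsilon>0$ and let $\kappa(a)=\Lambda_0\varepsilon^{1-p}+1+a-a_*$. We solve (5.2) backwards from $W(a^*)=\varepsilon$. Wherever $W$ is close to $\varepsilon$ or larger, $(Y-F)'\le-\kappa W^{p-1}+\Lambda_0<0$ a.e. Hence $W$ stays at least $\varepsilon$. The right-hand side of (5.2) grows sublinearly, so $Y$ is a barrier on all of $[a_*,a^*]$.

If $\Phi(b)-\Phi(a)-\ell$ were positive somewhere on $\Sigma$, it would attain its maximum at a triple with $a<b$. Lemma 5.1 excludes this, since $\kappa$ is strictly increasing. Therefore $G\le W$, so $G$ is bounded and $G(a^*)\le\varepsilon$. The statement at $a_*$ follows by considering $-u_n$.

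*Assertion (2).* Fix $\varepsilon>0$. By compactness, every triple with $a\le a'<b'\le b$ and $b'-a'$ small enough satisfies $b'-a'\le(W(a')+\varepsilon)\ell'$. We split $(a,b,\ell)$ along finer and finer partitions, sum, and let $\varepsilon\downarrow0$. For the last statement, take for $W$ an arbitrarily small constant.

*Assertion (3).* Let $J$ be a small compact interval centered at $a_0$. Let $Y_\varepsilon$ solve (5.2) with the same $\kappa$ and with $Y_\varepsilon(a_0)=Y(a_0)-\varepsilon$. Then $Y_\varepsilon\to Y$ uniformly on $J$.

Since $W_\varepsilon(a_0)<G(a_0)$, the function $\Phi_\varepsilon(b)-\Phi_\varepsilon(a)-\ell$ has a positive maximum among the triples with levels in $J$. Let $(a,b,\ell)$ be a maximizer, so that $a<b$.

For small $\varepsilon$ we have $G<W_\varepsilon$ at both endpoints of $J$. If $a$ or $b$ were an endpoint, splitting off a short piece there would increase the value, by upper semicontinuity and Assertion (2). So $a$ and $b$ are interior points, and Lemma 5.1 gives
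$$q+\frac{\ell}{b-a}\,\frac{\kappa(a)\kappa(b)}{N-1}\le0.$$
By Assertion (2) and the positivity of the maximum,
$$\Phi(b)-\Phi(a)\le\ell<\Phi_\varepsilon(b)-\Phi_\varepsilon(a).$$
Hence $\ell/(b-a)\to1/G(a_0)$ when first $\varepsilon\downarrow0$ and then $J$ shrinks to $a_0$. ∎

### 5.3 The one-dimensional solution

**Definition 5.3 (Needle solutions).** A *needle solution* $(I,h,z)$ consists of an open interval $I$, a weight $h>0$ on $I$ with $h^{1/(N-1)}$ concave, and a bounded function $z\in C^{1,1}_{\rm loc}(I)$. We require that $z'>0$, that $z'\to0$ at both ends of $I$, and that (1.4) holds a.e.

**Theorem 5.4 (Reduction to one dimension).** *The function $G$ is continuous. For each component $(a_-,a_+)$ of $\{G>0\}$ there is a needle solution with $z(I)=(a_-,a_+)$ and $z'=G(z)$.*

*Proof.* *Step 1: Semiconvexity.* Let $G(a_0)>0$. Choose a compact interval $J\subset(a_*,a^*)$ around $a_0$ and a constant $E_0$ with $\max_JF<E_0<E(a_0)$. Put
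$$\tilde E=\max\{E,E_0\},\qquad C=\frac{\Lambda_0^2}{4p'(E_0-\max_JF)}.$$
We claim that $\tilde E(a)+Ca^2/2$ is convex in the interior of $J$.

If not, then by upper semicontinuity a quadratic polynomial $Y$ with $Y''<-C$ touches $\tilde E$ strictly from above at some interior point $a_1$. Since $Y$ has no local minimum, $E(a_1)>E_0$. So $Y$ is a barrier near $a_1$ that touches $E$ there. Its function $\kappa$ is Lipschitz, and a.e. near $a_1$
$$\kappa'=W^{1-p}\Big(-Y''+\frac{Y'(Y'-f)}{W^p}\Big)\ge W^{1-p}(-Y''-C).$$
The right-hand side is bounded below by a positive constant. This contradicts Lemma 5.2(3) and proves the claim.

Thus $\tilde E$ is continuous near $a_0$, and so $E=\tilde E$ near $a_0$. Hence $\{G>0\}$ is open, and on this set $E$ is locally semiconvex and $G$ is locally Lipschitz. At its zeros, $G$ is continuous by upper semicontinuity.

*Step 2: The Riccati inequality.* On $\{G>0\}$ let $\kappa_G=-E'/G^{p-1}$, where $E'$ is the right derivative. By Step 1, $\kappa_G$ is locally the sum of a nonincreasing function and a linear function.

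Let $a_0$ be a point where $\kappa_G$ is differentiable, and let $q<\kappa_G'(a_0)$. We solve (5.2) with $\kappa(a)=\kappa_G(a_0)+q(a-a_0)$ and $Y(a_0)=E(a_0)$. Near $a_0$ we have a.e.
$$(Y-E)'=(\kappa_G-\kappa)\,G^{p-1}+\omega\,(Y-E)$$
with a bounded function $\omega$. The first term has the sign of $a-a_0$. An integrating factor shows that $Y>E$ for $a\ne a_0$ near $a_0$.

We apply Lemma 5.2(3) and let $q\uparrow\kappa_G'(a_0)$. This gives
$$G\,\kappa_G'+\frac{\kappa_G^2}{N-1}\le0\tag{5.4}$$
almost everywhere. The singular part of $\kappa_G'$ is nonpositive, so (5.4) also holds in the sense of measures.

*Step 3: Construction of the needle.* Let $z:I\to(a_-,a_+)$ be the inverse of a primitive of $1/G$, and let $h=\exp\int\kappa_G(z)\,dt$. Then (5.4) reads
$$(\log h)''+\frac{((\log h)')^2}{N-1}\le0,$$
which means that $h^{1/(N-1)}$ is concave. Since $E'=(p-1)G^{p-1}G'+f$ a.e., we have
$$\big(h\,G(z)^{p-1}\big)'=h\,\big(\kappa_GG^{p-1}+(p-1)G^{p-1}G'\big)(z)=-h\,f(z).$$
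Finally, $z'\to0$ at both ends of $I$, because $G(a_\pm)=0$. ∎

**Corollary 5.5 (Bounded entire solutions).** *Let $f$ be continuous.*

1. *A bounded nonconstant solution $u$ of (1.2) on a $\mathsf{CD}(0,N)$ space is Lipschitz. Theorem 5.4 holds for the function (1.3) on $[\inf u,\sup u]$, and $\{G>0\}$ is dense in this interval.*
2. *Given $a_*<a^*$, there is a nonconstant solution with values in $[a_*,a^*]$ on some $\mathsf{CD}(0,N)$ space if and only if there is a needle solution with values in $[a_*,a^*]$.*

*Proof.* *Assertion (1).* For the constant sequence, $\Sigma$ is the closure of the set of all triples $(u(x),u(y),d(x,y))$. Lipschitz continuity and density follow from Lemma 5.2(1) and (2).

It remains to see that (1.3) and (5.3) agree. For the function (5.3) we clearly have $\operatorname{lip}u\le G(u)$, and upper semicontinuity gives one inequality. Conversely, a geodesic from $x$ to $y$ contains an arc along which $u$ passes from $u(x)$ to $u(y)$ while staying between these values. Integrating $\operatorname{lip}u$ along this arc gives the other inequality.

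*Assertion (2).* One implication follows from (1). For the other, $\overline I$ with the measure $h\,dt$ is a $\mathsf{CD}(0,N)$ space when $h^{1/(N-1)}$ is concave [St06, Vi09]. The flux $h(z')^{p-1}$ vanishes at the finite ends of $I$. So (2.2) follows for $z$ by convexity and integration by parts. ∎

## 6 Discussion of the one-dimensional problem

We now determine when a positive source admits a needle solution under the Pohozaev condition.

**Proposition 6.1 (Rigidity on needles).** *Let $F$ be Lipschitz on $[0,M]$ with $F(0)=0$. Assume that $f=F'$ has a positive essential infimum on each compact subset of $(0,M]$. If $p<N$, assume also that (1.6) holds a.e.*

*If there is a needle solution with range $(a_-,a_+)\subset(0,M)$, then $p<N$, $a_-=0$, and $F(s)=cs^{p^*}$ on $[0,a_+]$ for some $c>0$.*

*Proof.* *Step 1: The interval.* We reverse the orientation of $I$, so that $z$ decreases. The flux $j=h|z'|^{p-1}$ is positive and satisfies $j'=hf(z)>0$. So $j$ cannot tend to $0$ at the right end of $I$, and $h$ must be unbounded there.

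A positive concave function is bounded on bounded intervals, and it is constant if defined on $\mathbb R$. Hence $I=(0,\infty)$ after a translation, $h$ is nondecreasing, $h(t)/t^{N-1}$ is nonincreasing, and $j(0+)=0$. For $H(t)=\int_0^th$, concavity gives
$$\frac{th}N\le H\le th,\qquad\frac{h'}h\le\frac{N-1}t,\qquad Hh'\le\Big(1-\frac1N\Big)h^2.\tag{6.1}$$
For the last inequality, write $h=k^{N-1}$ and use $k'(t)H(t)\le\int_0^tk^{N-1}k'\le k(t)^N/N$.

If $a_->0$, then $|z'|^{p-1}\ge cH/h\to\infty$, which is impossible. So $a_-=0$. Next, $|z'|^{p-1}=j/h\ge ct^{1-N}$ for $t\ge1$. Since $z'$ is integrable, $p<N$.

*Step 2: The Pohozaev function.* Let
$$\mathcal E=\frac{|z'|^p}{p'}+F(z),\qquad\psi=zj,\qquad P=H\mathcal E-\frac\psi{p^*}.$$
Then $\mathcal E'=-(h'/h)|z'|^p$ and $\psi'=h\,(zf(z)-|z'|^p)$. Using $\frac1{p'}+\frac1{p^*}=1-\frac1N$, we find
$$P'=h|z'|^p\Big(1-\frac1N-\frac{Hh'}{h^2}\Big)+h\Big(F(z)-\frac{zf(z)}{p^*}\Big).\tag{6.2}$$
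Both terms are nonnegative, and $P(0+)=0$. If $P\equiv0$, then $sf=p^*F$ a.e. on $(0,a_+)$, which proves the proposition. It remains to exclude that $P\ge c>0$ for large $t$.

*Step 3: Two-sided bounds.* In this step $t$ is large, and $\asymp$ denotes comparability up to positive constants. Since $j$ increases,
$$|z'(s)|^{p-1}\le(t/s)^{N-1}|z'(t)|^{p-1}\qquad\text{for }s\le t.\tag{6.3}$$
Thus $z(t)\ge\int_t^{2t}|z'|\ge ct|z'(t)|$. As $\mathcal E\to0$ at infinity, (6.1) yields
$$F(z(t))\le\mathcal E(t)=\int_t^\infty\frac{h'}h|z'|^p\le C\,\frac{z(t)^p}{t^p}.$$

By (1.6), $F(s)/s^{p^*}$ is nonincreasing, so $F(s)\ge cs^{p^*}$. Hence $z\le Ct^{-\gamma}$ with $\gamma=(N-p)/p=N/p^*$. We also have $H\le Ct^N$ and
$$c\le P\le H\mathcal E\le CHz^pt^{-p}\le C.$$
These bounds force $z\asymp t^{-\gamma}$ and $H\asymp t^N$, and so $h\asymp t^{N-1}$.

For a large constant $L$ we therefore have $z(t/L)\ge2z(t)$. By (6.3),
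$$z(t)\le\int_{t/L}^t|z'|\le Ct|z'(t)|.$$
Thus $|z'|\asymp z/t$, and $\psi\asymp1$.

*Step 4: The contradiction.* By (6.2), $hF(z)\le P'+(\psi'+h|z'|^p)/p^*$. Since $P\ge0$, this gives
$$\frac hH\,\frac\psi{p^*}\le h\mathcal E\le\Big(1-\frac1N\Big)h|z'|^p+P'+\frac{\psi'}{p^*}.$$
Dividing by $\psi$, we obtain
$$\frac{(\log H)'}{p^*}\le-\Big(1-\frac1N\Big)(\log z)'+\frac{P'}\psi+\frac{(\log\psi)'}{p^*}.$$
The function $P$ is monotone and bounded, and $\psi\asymp1$. Integration therefore yields
$$\gamma\log t\le\Big(1-\frac1N\Big)\gamma\log t+O(1),$$
which is false for large $t$. ∎

**Example 6.2 (Oscillating sources).** Let $f(s)=b(s)s^q$, where $q>0$ and $b$ is continuous with $1\le b\le L$. Then
$$\frac{q+1}L\,F\le sf\le L(q+1)F.$$
So (1.7) holds if $pL<q+1<p^*/L$. The factor $b$ may be nowhere differentiable, and in that case no quotient of $f$ by a power is monotone.

## 7 Proof of the Liouville theorems

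In this section $F(s)=\int_0^sf$.

### 7.1 The main results

**Theorem 7.1 (Liouville theorem under the Pohozaev condition).** *Let $1<p<N$. Let $f\in C([0,M])$ be positive on $(0,M]$ and satisfy (1.6). Let $u:X\to[0,M]$ solve (1.2) on a $\mathsf{CD}(0,N)$ space $X$. Then either $u\equiv0$, or $f(s)=cs^{p^*-1}$ on $[0,\sup u]$ for some $c>0$.*

*Proof.* A positive constant is not a solution, as one sees by testing (2.2) with $tv$, where $v\ge0$ is nonzero, and letting $t\downarrow0$. So let $u$ be nonconstant.

By Corollary 5.5 and Proposition 6.1, every component of $\{G>0\}$ has the form $(0,a_+)$, and $F$ is a multiple of $s^{p^*}$ on it. Hence there is only one component. It is dense in $[\inf u,\sup u]$, so $a_+=\sup u$. ∎

**Theorem 7.2 (Universal bounds).** *Let $p,N\in(1,\infty)$, and let $f\in C([0,\infty))$ be positive on $(0,\infty)$. Let $u\ge0$ solve (1.2) in an open subset $\Omega$ of a $\mathsf{CD}(0,N)$ space $X$.*

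1. *If (1.7) holds for all $s>0$, then*
$$F(u(x))\le C(N,p,\alpha,\beta)\,R^{-p}u(x)^p\qquad\text{whenever }\overline B_R(x)\subset\Omega.$$
*In particular, $u\equiv0$ if $\Omega=X$.*
2. *If (1.7) holds for all large $s$ and $\Omega=X$, then $u$ is bounded.*

*Proof.* *Assertion (1).* Let $Q(s)=F(s)^{1/p}/s$ and $Q(0)=0$. Condition (1.7) means that $F(s)/s^\beta$ is nondecreasing and $F(s)/s^\alpha$ is nonincreasing. So $Q$ is continuous, and
$$Q(s')\le2Q(s)\quad\Longrightarrow\quad s'\le Ms,\qquad\text{where }M=2^{p/(\beta-p)}.$$

Suppose that the assertion fails. Then there are spaces $X_n$, sources $f_n$, solutions $u_n$, and balls $\overline B_{R_n}(y_n)\subset\Omega_n$ with $R_nQ_n(u_n(y_n))\to\infty$.

Let $x_n$ maximize $(R_n-d(x,y_n))\,Q_n(u_n(x))$ over this ball. Put $s_n=u_n(x_n)$ and $\varrho_n=\frac12(R_n-d(x_n,y_n))$. Then $\varrho_nQ_n(s_n)\to\infty$. On $B_{\varrho_n}(x_n)$ we have $Q_n(u_n)\le2Q_n(s_n)$, and hence $u_n\le Ms_n$.

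We multiply the distance by $Q_n(s_n)$, which preserves $\mathsf{CD}(0,N)$. The functions $\tilde u_n=u_n/s_n$ then take values in $[0,M]$ on balls around $x_n$ whose radii tend to infinity, and $\tilde u_n(x_n)=1$. They solve (1.2) with the source $\tilde f_n=\tilde F_n'$, where
$$\tilde F_n(s)=\frac{F_n(s_ns)}{F_n(s_n)}.$$

The value $\tilde F_n(s)$ lies between $s^\alpha$ and $s^\beta$. By (1.7), the sources $\tilde f_n$ are uniformly bounded on $[0,M]$ and uniformly positive on compact subsets of $(0,M]$. Along a subsequence, $\tilde F_n$ converges uniformly to a function that satisfies (1.7) a.e.

We are now in the setting of Section 5. Since $\alpha<p^*$, Proposition 6.1 shows that the limit admits no needle solution. By Theorem 5.4, $G\equiv0$. By Lemma 5.2(2), all triples in $\Sigma$ have equal levels. Therefore
$$\varepsilon_n:=\frac1n+\sup_{B_3(x_n)}|\tilde u_n-1|\longrightarrow0.$$

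Let $\zeta_n=1+\varepsilon_n(4-2d(\cdot,x_n))$ and $v_n=(\zeta_n-\tilde u_n)_+$ on $B_3(x_n)$. The function $v_n$ has compact support in this ball, and $v_n\ge\varepsilon_n$ on $B_1(x_n)$. Testing (2.2) with $v_n$ gives
$$\frac{(2\varepsilon_n)^p}p\,\mathfrak m(B_3(x_n))\ge c\,\varepsilon_n\,\mathfrak m(B_1(x_n)),$$
with $c>0$ independent of $n$. Since $\mathfrak m(B_3(x_n))\le3^N\mathfrak m(B_1(x_n))$ and $p>1$, this contradicts $\varepsilon_n\to0$.

*Assertion (2).* Let (1.7) hold for $s\ge s_0$, and redefine $Q(s)=Q(s_0)$ for $s<s_0$. Suppose that $u(y_n)\to\infty$. We repeat the argument with $R_n=1$. Then $s_n\to\infty$.

On $[s_0/s_n,M]$ the sources $\tilde f_n$ obey the same bounds as before. On $[0,s_0/s_n]$ they satisfy $\tilde f_n\le Cs_n/F(s_n)\to0$. The limit again satisfies (1.7), and we reach the same contradiction. ∎

**Corollary 7.3 (The theorems of Gidas–Spruck and Serrin–Zou).** *Let $p,N\in(1,\infty)$ and $p-1<q<p^*-1$. On a $\mathsf{CD}(0,N)$ space, the only nonnegative solution of $-\Delta_pu=u^q$ is $u\equiv0$. Every nonnegative solution in a neighborhood of $\overline B_R(x)$ satisfies*
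$$u(x)\le C(N,p,q)\,R^{-p/(q+1-p)}.$$

*Proof.* Apply Theorem 7.2(1) with $\alpha=\beta=q+1$. ∎

### 7.2 Optimality of the exponent

Let $1<p<N$, with $N$ real. The half-line $[0,\infty)$ with the measure $t^{N-1}dt$ satisfies $\mathsf{CD}(0,N)$. A direct computation shows that
$$z(t)=\big(1+t^{p'}\big)^{-(N-p)/p}\qquad\text{solves}\qquad-\Delta_pz=N\Big(\frac{N-p}{p-1}\Big)^{p-1}z^{p^*-1}$$
on this space. Hence the exceptional case in Theorem 7.1 occurs for all such $p$ and $N$. For the same reason, the strict inequalities $\alpha<p^*$ in Theorem 7.2 and $q<p^*-1$ in Corollary 7.3 cannot be relaxed.
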